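\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SB}{SB}
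\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}

\title{Retract rational varieties which are not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective complex sixfolds which are retract rational but not stably rational. They do not become stably rational after multiplication by any other variety, and their stable birational types depend on arbitrarily many parameters. The examples are fibered over the plane in norm one tori. The bound on the number of parameters adapts a valuation-theoretic descent argument of D.~Ofek. The proofs rely on the specialization theorem of J.~Nicaise and E.~Shinder.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
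\tableofcontents

\section{Introduction}

Let $X$ be a variety over an algebraically closed field $k$ of characteristic zero. One calls $X$ \emph{stably rational} if $X\times\bP^m$ is rational for some $m$, and a \emph{direct factor} of a rational variety if $X\times Y$ is rational for some variety $Y$. Following D.~Saltman \cite{Sal}, one calls $X$ \emph{retract rational} if the identity map of a dense open subset of $X$ factors through an open subset of an affine space. There are implications
$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{direct factor}\Rightarrow\text{retract rational}\Rightarrow\text{unirational};$$
see \cite[Section 1]{CTS07}. Over $\bC$, the first and the last are strict by \cite{BCSS} and \cite{AM} respectively. It is a long-standing question whether every retract rational complex variety is stably rational. Two classes of examples show what is at stake:
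\begin{itemize}
\item Over non-closed fields there are tori which are retract rational but not stably rational. The first examples came from R.~Swan's work on Noether's problem \cite{Swan}; see \cite{EM,Sal,Vos}. They become rational over the algebraic closure.
\item The center of the generic division algebra of prime degree $p$ is retract rational \cite{Sal}. It is known to be stably rational for $p\leq 7$ \cite{BL}. See \cite{Bel} for recent progress on its rationality.
\end{itemize}
In this paper we answer the question in the negative.

We measure the failure of stable rationality by counting parameters. Call an algebraically closed subfield $F\subset k$ a \emph{stable field of definition} of $X$ if $X$ is stably birational to $Y_k$ for some $F$-variety $Y$. The \emph{essential dimension} of the stable birational type of $X$ is
$$\ed(X)=\min\big\{\trdeg_{\bQ}(F)\mid F\text{ is a stable field of definition of }X\big\}.$$
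A stably rational variety has essential dimension zero.

\subsection{Overview of previous techniques}
The usual obstructions to stable rationality over $\bC$ are unramified cohomology and the non-existence of a decomposition of the diagonal \cite{AM,Voi,CTP}. They vanish on retract rational varieties. The obstruction used for tori is the Galois action on the geometric Picard group, and it is empty over $\bC$. A tool which deals with stable birational types themselves was introduced by J.~Nicaise and E.~Shinder \cite{NS}; see also M.~Kontsevich and Yu.~Tschinkel \cite{KT}. We recall it in the form given by Nicaise and J.~C.~Ottem. Let $K$ be the field of Puiseux series over $k$ and $R$ its valuation ring. The remaining terms are defined in Section~\ref{sect.notation}.

\begin{theorem}[{\cite{NS}, \cite[Section 3.3]{NO21}}]\label{thm.vol}
There is a ring homomorphism
$$\Vol:\bZ[\SB_K]\to\bZ[\SB_k]$$
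such that for every proper strictly semistable $R$-scheme $\cY$ with integral generic fiber,
$$\Vol([\cY_K])=\sum_{E}(-1)^{\codim E}[E].$$
The sum is over the strata $E$ of $\cY_k$, and codimension is taken in $\cY_k$.
\end{theorem}

Nicaise and Ottem \cite{NO22} prove stable irrationality by finding a degeneration with a stratum that cannot cancel in this sum. Shinder \cite{Shi} used the theorem to show that stable birational types vary in families of hypersurfaces. In both cases one must already know how to tell the strata apart.

The descent argument in our bound on $\ed(X)$ comes from a different subject. To bound the essential dimension of a reductive group, D.~Ofek \cite{Ofek} starts from a loop torsor over a valued field, in the sense of P.~Gille and A.~Pianzola \cite{GP}. Such a torsor has a residual part, which lives over the residue field. An anisotropy condition makes the residual part unique. He deduces that it descends to the residue field of a field of definition \cite[Lemma 10.2, Corollary 10.3]{Ofek}. The torsor is chosen so that the residual part is governed by a torus, and the bound is then read off from a character lattice.

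\subsection{Main results}
We bound the essential dimension of stable birational types in two steps:
\begin{enumerate}
\item We show that the residual part $\Vol([X])$ of a $K$-variety $X$ descends to the residue field of every stable field of definition of $X$.
\item We choose $X$ so that one term of $\Vol([X])$ is a torus over the function field of a curve $A$ of positive genus. The curve can be recovered from this term by the Albanese map. The lattice of the torus is then a stable birational invariant, and it prevents the term from cancelling.
\end{enumerate}
In the first step Theorem~\ref{thm.vol} replaces the uniqueness theorem for loop torsors. We borrow from \cite{Ofek} the form of its descent argument, but none of its theorems. The outcome is the following inequality, in which the torus is allowed to be any rationally connected variety.

\begin{theorem}\label{thm.main}
Let $W$ be a smooth projective $k$-variety and $\pi=(w_0:w_1):W\to\bP^1$ a surjective morphism. Assume that the generic fiber of $\pi$ is geometrically rationally connected, and that its Picard lattice is not stably permutation. Let $A=\{c=0\}\subset\bP^2$ be a smooth curve of degree $d\geq3$. Let $g_0,g_1$ be general linear forms and $h_0,h_1$ general forms of degree $d+1$ on $\bP^2$. Define $X\subset(\bP^2\times W)_K$ by
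\begin{equation}\label{e.X}
c\cdot(w_1g_0-w_0g_1)=t\cdot(w_1h_0-w_0h_1).
\end{equation}
Then $X$ is a smooth projective $K$-variety, and:
\begin{enumerate}
\item $\ed(X)\geq\ed(A)+1$.
\item $X\times Y$ is not stably rational for any $K$-variety $Y$.
\end{enumerate}
\end{theorem}

The generic fiber of $X\to\bP^2_K$ is a base change of the generic fiber of $\pi$. Hence $X$ is retract rational as soon as the latter is retract rational over $k(\bP^1)$. For an explicit example, consider the norm form of the quintic extension $u^5-u=w$ of $\Qbar(w)$:
$$N(w;\xi)=\Res_u\big(u^5-u-w,\ \xi_0+\xi_1u+\xi_2u^2+\xi_3u^3+\xi_4u^4\big).$$

\begin{theorem}\label{thm.concrete}
Let $F_0,F_1\in k[x,y]$ be polynomials of degree $e\geq4$ whose coefficients are algebraically independent over $\bQ$. Let $X$ be a smooth projective model of the sixfold
\begin{equation}\label{e.sixfold}
N\Big(\frac{F_1(x,y)}{F_0(x,y)};\ \xi_0,\dots,\xi_4\Big)=1.
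\end{equation}
\begin{enumerate}
\item $X$ is retract rational.
\item $\ed(X)\geq\binom{e+1}{2}-8\geq 2$. In particular, $X$ is not stably rational.
\item $X\times Y$ is not stably rational for any $k$-variety $Y$.
\end{enumerate}
\end{theorem}

The bound in Part (2) has the correct order of growth, since the pair $(F_0,F_1)$ has only $2\binom{e+2}{2}$ coefficients. For Parts (1) and (3), one transcendental parameter is enough.

\begin{corollary}\label{cor.main}
Assume that $k$ is not algebraic over $\bQ$, for example $k=\bC$. In every dimension $n\geq6$ there is a smooth projective retract rational $k$-variety which is not a direct factor of a rational variety, and hence not stably rational.
\end{corollary}

We know of no earlier example of a retract rational variety over an algebraically closed field which is not stably rational. The examples over non-closed fields mentioned above do not have property (3), because every retract rational torus is a direct factor of a rational variety. Our method leaves the following cases open.

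\begin{question}
Is there a retract rational variety which is not stably rational over $\Qbar$, or of dimension less than $6$ over $\bC$? Is every complex direct factor of a rational variety stably rational?
\end{question}

\subsection{Outline of the paper}
Section~\ref{sect.notation} fixes notation. Section~\ref{sect.lattices} explains how Picard lattices distinguish varieties over an algebraically closed field. Section~\ref{sect.descent} contains the descent lemma, which is the first step above. In Section~\ref{sect.degeneration} we compute $\Vol([X])$, and in Section~\ref{sect.proof} we prove Theorem~\ref{thm.main}. Section~\ref{sect.tori} treats norm one tori and contains the proofs of Theorem~\ref{thm.concrete} and Corollary~\ref{cor.main}.

\section{Notation}\label{sect.notation}

All fields contain $\Qbar$, and $k$ is algebraically closed. A variety is an integral separated scheme of finite type over a field. By resolution of singularities, every stable birational class contains a smooth projective variety. If $k\subset k'$ are algebraically closed and $X$ is a $k$-variety, then by definition
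\begin{equation}\label{e.monotone}
\ed(X_{k'})\leq\ed(X).
\end{equation}

We write $\SB_k$ for the set of stable birational classes $[Y]$ of $k$-varieties. It is a commutative monoid under products, and $\bZ[\SB_k]$ is its monoid ring. The irregularity $q(Y)=\dim H^0(Y,\Omega^1_Y)$ of a smooth projective variety depends only on $[Y]$ and is additive in products. It therefore defines a grading of $\bZ[\SB_k]$ by non-negative integers.

We set
$$K=\bigcup_{n\geq1}k(\!(t^{1/n})\!),\qquad R=\bigcup_{n\geq1}k[[t^{1/n}]].$$
The field $K$ is algebraically closed and carries the $t$-adic valuation, with residue field $k$. A flat separated $R$-scheme $\cY$ of finite presentation is \emph{strictly semistable} if, Zariski locally, it admits a smooth morphism to
$$\Spec R[z_1,\dots,z_r]/(z_1\cdots z_r-t^a)$$
for some $r\geq1$ and some rational $a>0$. A \emph{stratum} of $\cY_k$ is a connected component of an intersection of irreducible components of $\cY_k$.

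Let $\cG$ be a profinite group. A \emph{$\cG$-lattice} is a free abelian group of finite rank with a continuous action of $\cG$. It is a \emph{permutation} lattice if it has a $\cG$-stable basis. A lattice $M$ is \emph{stably permutation} if $M\oplus P\cong P'$ for some permutation lattices $P,P'$. This property is preserved by restriction to closed subgroups.

Let $Y$ be a smooth projective geometrically rationally connected variety over a field $F$. Then $q(Y_{\overline F})=0$ and $Y_{\overline F}$ is simply connected, so $\Pic(Y_{\overline F})$ is a $\Gal(\overline F/F)$-lattice. We call it the \emph{Picard lattice} of $Y$. It does not change when $\overline F$ is enlarged, and the Picard lattice of a product of such varieties is the direct sum of the Picard lattices of the factors.

\section{Preliminaries about Picard lattices}\label{sect.lattices}

We will use the following classical result; see \cite[Proposition 2.A.1]{CTS87b}.

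\begin{fact}\label{fact.pic}
Let $Y,Y'$ be smooth projective geometrically rationally connected varieties over a field $F$, with Picard lattices $M,M'$. If $Y$ and $Y'$ are stably birational over $F$, then $M\oplus P\cong M'\oplus P'$ for some permutation lattices $P,P'$.
\end{fact}

\begin{lemma}\label{lem.quotient}
Let $\cG\to\Gamma$ be a continuous surjection onto a finite group and $M$ a $\Gamma$-lattice. If $M\oplus\bZ^s$ is stably permutation as a $\cG$-lattice for some $s\geq0$, then $M$ is stably permutation as a $\Gamma$-lattice.
\end{lemma}
\begin{proof}
Let $H$ be the kernel. If $P$ is a permutation $\cG$-lattice, then $P^H$ is a permutation $\Gamma$-lattice, with the sums over the $H$-orbits as a basis. Now take $H$-invariants in an isomorphism $M\oplus\bZ^s\oplus P\cong P'$.
\end{proof}

The next lemma turns Fact~\ref{fact.pic} into a statement about varieties over $k$. Let $A$ be a smooth projective $k$-curve of genus $p_A\geq1$, and let $n\geq1$. By a \emph{fibration over $A^n$} we mean a smooth projective $k$-variety $Y$ together with a surjective morphism $Y\to A^n$ whose generic fiber is geometrically rationally connected. Call the fibration \emph{neutral} if the Picard lattice of its generic fiber is stably permutation.

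\begin{lemma}\label{lem.albanese}
Let $Y$ be a fibration over $A^n$.
\begin{enumerate}
\item We have $q(Y)=np_A$.
\item If $Y'$ is a fibration over $A^n$ and $[Y]=[Y']$, then $Y$ is neutral if and only if $Y'$ is.
\item Assume $n=1$. If $f\subset k$ is a stable field of definiti on of $Y$, then $A\cong(A_0)_k$ for some curve $A_0$ over $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
A morphism from $Y\times\bP^m$ to an abelian variety is constant on the general fibers over $A^n$, because these are rationally connected. So it factors through a rational map from $A^n$, which is necessarily a morphism. Hence the Albanese map of $Y\times\bP^m$ is the composition
$$Y\times\bP^m\to A^n\hookrightarrow J(A)^n,$$
where $J(A)$ is the Jacobian. This proves (1) and shows that the Albanese image of $Y\times\bP^m$ is $A^n$.

The Albanese map is a birational invariant of smooth projective varieties. So a birational map $Y\times\bP^m\dashrightarrow Y'\times\bP^{m'}$ lies over an automorphism $\sigma$ of $A^n$. The generic fiber of $Y$ is therefore stably birational, over $k(A^n)$, to the base change by $\sigma$ of the generic fiber of $Y'$. Being stably permutation is unaffected by an automorphism of the ground field, and (2) follows from Fact~\ref{fact.pic}.

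For (3), choose a smooth projective $f$-variety $Y_0$ with $[(Y_0)_k]=[Y]$. The Albanese map commutes with extension of algebraically closed fields, so we may take $A_0$ to be the Albanese image of $Y_0$.
\end{proof}

\section{Descent to the residue field}\label{sect.descent}

The following lemma plays the role of \cite[Lemma 10.2, Corollary 10.3]{Ofek}.

\begin{lemma}\label{lem.descent}
Let $X$ be a $K$-variety and $F\subset K$ a stable field of definition of $X$. Let $f\subset k$ be the residue field of the $t$-adic valuation restricted to $F$.
\begin{enumerate}
\item If the valuation is trivial on $F$, then $\Vol([X])=[Y_0]$ for a single $k$-variety $Y_0$.
\item If the valuation is non-trivial on $F$, then $\trdeg_\bQ(F)\geq\trdeg_\bQ(f)+1$, and $f$ is a stable field of definition of every class which occurs in $\Vol([X])$ with non-zero coefficient.
\end{enumerate}
\end{lemma}
\begin{proof}
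Note that $f$ is algebraically closed because $F$ is. Choose a smooth projective $F$-variety $Y$ with $[Y_K]=[X]$.

(1) In this case $F\subset R$, so $Y_R$ is a smooth proper model of $Y_K$. Its special fiber is integral, and it is the only stratum.

(2) The valuation is trivial on $\bQ$. Lifts of a transcendence basis of $f$, together with an element of $F$ of positive valuation, are algebraically independent over $\bQ$. This gives the inequality.

The variety $Y$ is defined over a subfield $F_1\subset F$ which is finitely generated over $\Qbar$. We may assume that $F_1$ contains a non-zero element of positive valuation. Being finitely generated, $F_1$ lies in $k(\!(t^{1/n})\!)$ for some $n$. Its closure $F_2$ in this field is a complete discretely valued field whose residue field is contained in $f$. The residue characteristic is zero, so semistable reduction \cite{KKMS} gives a finite extension $F_3/F_2$ and a regular projective model $\cY$ of $Y_{F_3}$ over the valuation ring of $F_3$, whose special fiber is a reduced divisor with strict normal crossings.

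Embed $F_3$ in $K$ over $F_2$. This embedding respects the valuations because $F_2$ is complete. The residue field of $F_3$ is algebraic over that of $F_2$, so it is identified with a subfield of $f$. Zariski locally, $\cY$ is smooth over a scheme $z_1\cdots z_r=\tau$, where $\tau$ is a uniformizer of $F_3$. In $R$, the element $\tau$ is a unit times $t^a$ for some rational $a>0$, and the unit can be absorbed into $z_1$. Thus $\cY_R$ is a proper strictly semistable model of $Y_K$. Its special fiber is defined over the algebraically closed field $f$, and hence so is each stratum. Now apply Theorem~\ref{thm.vol}.
\end{proof}

\section{The degeneration}\label{sect.degeneration}

In this section and the next we keep the notation of Theorem~\ref{thm.main}. Let $M$ be the Picard lattice of the generic fiber of $\pi$. Let $L/k(\bP^1)$ be the finite Galois extension cut out by the action on $M$, and let $\Gamma$ be its Galois group. By hypothesis, $M$ is not stably permutation as a $\Gamma$-lattice. Let $\Sigma\subset\bP^1$ be the finite set formed by the critical values of $\pi$ and the branch points of $L$. The variety $W$ is rationally connected by \cite{GHS}.

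Put
$$g=w_1g_0-w_0g_1,\qquad h=w_1h_0-w_0h_1.$$
These are sections of line bundles on $\bP^2\times W$. The word ``general'' in Theorem~\ref{thm.main} refers to the following conditions.
\begin{enumerate}
\item[(G1)] The forms $g_0,g_1$ are linearly independent and have no common zero on $A$. The finite morphism $\gamma=(g_0:g_1):A\to\bP^1$ is \'etale over $\Sigma$.
\item[(G2)] The zero scheme of $h$ on $Z=\{c=g=0\}\subset\bP^2\times W$ is a smooth divisor.
\end{enumerate}
Condition (G1) is open. It can be achieved by projecting from a point outside $A$ and composing with a general automorphism of $\bP^1$. Under (G1) we have
$$Z=A\times_{\bP^1}W.$$
At each point of $Z$ one of $\gamma,\pi$ is smooth, so $Z$ is smooth. It is flat over $A$, and its generic fiber is the base change along $\gamma$ of the generic fiber of $\pi$. Hence $Z$ is a fibration over $A$. As $h_0,h_1$ vary, the sections $h$ form a base point free linear system. So (G2) holds for general $h_0,h_1$ by Bertini's theorem.

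Finally, let $D=\{g=0\}\subset\bP^2\times W$. Since $g_0,g_1$ are linearly independent, $D$ is the projectivization of a rank two vector bundle on $W$. It is smooth, and $[D]=[W]$.

Degenerations of the shape \eqref{e.X} are used throughout \cite{NO22}. We include the computation for completeness.

\begin{proposition}\label{prop.volume}
The scheme $X$ is a smooth projective $K$-variety, and
\begin{equation}\label{e.volume}
\Vol([X])=[W]+[A\times W]-[Z].
\end{equation}
\end{proposition}
\begin{proof}
Let $\cX\subset(\bP^2\times W)_{k[[t]]}$ be given by $cg=th$. Its special fiber is the union of the smooth divisors $A\times W$ and $D$, which meet transversally along $Z$. Let $\cX'\to\cX$ be the blow-up of the ideal $(c,t)$. It is an isomorphism on generic fibers. We trivialize the line bundles near a point of the special fiber and regard $c,g,h$ as functions. There are three cases.

If only one of $c,g$ vanishes at the point, the equation reads $c=th/g$ or $g=th/c$. So $\cX$ is smooth over $k[[t]]$ there, and the ideal $(c,t)$ is principal.

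If $c=g=0$ and $h\neq0$, the equation reads $c\cdot(g/h)=t$, and the functions $c$ and $g/h$ are part of a system of local coordinates. So $\cX$ is strictly semistable there, and again $(c,t)$ is principal.

If $c=g=h=0$, then $c,g,h$ are part of a system of local coordinates by (G2). Thus $\cX$ is smooth over the hypersurface $cg=th$ in $\bA^3_{k[[t]]}$, and we may compute the blow-up on this hypersurface. In the chart $c=tc'$ we have $h=c'g$, and the chart is the affine plane over $k[[t]]$ with coordinates $c',g$. In the chart $t=ct'$ we have $g=t'h$, and the chart is the hypersurface $ct'=t$ with coordinates $c,t',h$.

Hence $\cX'$ is strictly semistable. The charts show that its special fiber has two components. One is the blow-up of $A\times W$ along $\{g=h=0\}$, the other is isomorphic to $D$, and their intersection is isomorphic to $Z$. In particular the generic fiber is smooth. It is geometrically connected because the special fiber is reduced and connected. Theorem~\ref{thm.vol}, applied to $\cX'_R$, gives \eqref{e.volume}.
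\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sect.proof}

The last two terms of \eqref{e.volume} are both fibrations over $A$, and the point is that they do not cancel. For Part (2) we need the same for their products.

\begin{lemma}\label{lem.nocancel}
For $n\geq1$ and $0\leq j\leq n$, consider the fibration
$$Y_{n,j}=Z^{j}\times(A\times W)^{n-j}\to A^n.$$
It is neutral if and only if $j=0$. In particular, $[Y_{n,j}]\neq[Y_{n,0}]$ for $j\geq1$.
\end{lemma}
\begin{proof}
View $k(A)$ as an extension of $k(\bP^1)$ by means of $\gamma$. By (G1), the extensions $L$ and $k(A)$ have disjoint branch loci. Their intersection is then unramified over $\bP^1$, hence trivial. Since $L$ is Galois, $L\otimes_{k(\bP^1)}k(A)$ is a field. It is the function field of a connected Galois cover $\widetilde A\to A$ with group $\Gamma$.

The extension $k(\widetilde A^n)/k(A^n)$ is Galois with group $\Gamma^n$. The Picard lattice of the generic fiber of $Y_{n,j}$ is
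$$M_1\oplus\dots\oplus M_j\oplus\Pic(W)^{\oplus(n-j)}.$$
Here $M_i$ is a copy of $M$ on which $\Gamma^n$ acts through its $i$-th factor, and the action on $\Pic(W)$ is trivial. For $j=0$ this is a permutation lattice.

Let $j\geq1$, and restrict to the absolute Galois group $\cG$ of $k(A\times\widetilde A^{n-1})$. This group surjects onto the first factor of $\Gamma^n$ and maps trivially to the others. As a $\cG$-lattice, the Picard lattice is therefore $M\oplus\bZ^s$ for some $s$. It is not stably permutation by Lemma~\ref{lem.quotient}. The last assertion follows from Lemma~\ref{lem.albanese}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(1)]
We have $[Z]\neq[A\times W]$ by Lemma~\ref{lem.nocancel} with $n=1$. We also have $[Z]\neq[W]$, because $q(W)=0$ while $q(Z)=p_A\geq1$. Hence $[Z]$ occurs in \eqref{e.volume} with coefficient $-1$.

Let $F\subset K$ be a stable field of definition of $X$, with residue field $f$. Since $\Vol([X])$ has a negative coefficient, Lemma~\ref{lem.descent}(1) shows that the valuation is non-trivial on $F$. By Lemma~\ref{lem.descent}(2), $f$ is a stable field of definition of $Z$. By Lemma~\ref{lem.albanese}(3), the curve $A$ is defined over $f$. We conclude that
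\[\trdeg_\bQ(F)\geq\trdeg_\bQ(f)+1\geq\ed(A)+1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(2)]
Suppose that $X\times Y$ is stably rational. Since $\Vol$ is a ring homomorphism, $\Vol([X])$ is a unit in $\bZ[\SB_k]$. With respect to the grading by irregularity, it has two homogeneous components: $[W]$ in degree $0$, and
$$v=[A\times W]-[Z]$$
in degree $p_A>0$.

In a non-negatively graded commutative ring $S$, the components of positive degree of a unit are nilpotent. Indeed, the map $\sum s_i\mapsto\sum s_iz^i$ is a ring homomorphism $S\to S[z]$, and the non-constant coefficients of an invertible polynomial are nilpotent. Thus $v^n=0$ for some $n\geq1$. On the other hand,
$$v^n=\sum_{j=0}^n(-1)^j\binom nj[Y_{n,j}],$$
and by Lemma~\ref{lem.nocancel} the class $[Y_{n,0}]$ occurs in this sum with coefficient $1$. This is a contradiction.
\end{proof}

\section{Norm one tori}\label{sect.tori}

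\subsection*{Definition of $W$}
Let $E=\Qbar(u)$, viewed as an extension of $\Qbar(w)$ by $w=u^5-u$. This polynomial has four simple critical points with distinct critical values. The Galois group of the normal closure of $E$ is therefore a transitive subgroup of $S_5$ containing a transposition, so it is $S_5$. The same holds with $\Qbar$ replaced by $k$.

Let $T=R^{(1)}_{E/\Qbar(w)}\mathbb{G}_m$ be the norm one torus. It is given by $N(w;\xi)=1$, and its character lattice is
$$J=\bZ^5/\bZ(1,1,1,1,1).$$
Let $W^\circ\subset\bA^1\times\bA^5$ be the hypersurface $N(w;\xi)=1$. It is smooth because $N$ is homogeneous in $\xi$. It is irreducible because all fibers over $\bA^1$ have dimension $4$ and the generic fiber is $T$. Fix a smooth projective compactification $W$ of $W^\circ$ over $\Qbar$ on which $w$ extends to a morphism $\pi=(w_0:w_1):W\to\bP^1$, with $w=w_1/w_0$. The generic fiber of $\pi$ is a smooth projective compactification of $T$, so it is geometrically rational.

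\begin{fact}[{\cite[Proposition 9.1]{CTS87a}, \cite[Theorem 3.14]{Sal}}]\label{fact.retract}
The norm one torus of a separable field extension of prime degree is retract rational over the ground field.
\end{fact}

\subsection*{The Picard lattice}
The next lemma is the reason why $T$ is not stably rational, a result due to L.~Le Bruyn \cite{LB}; see also \cite{Endo}. We give a direct proof.

\begin{lemma}\label{lem.lattice}
The Picard lattice $M$ of the generic fiber of $W_k\to\bP^1_k$ is not stably permutation.
\end{lemma}
\begin{proof}
Taking divisors of characters on the boundary of $T$ gives an exact sequence of Galois lattices
$$0\to J\to P_0\to M\to0,$$
in which $P_0$ is a permutation lattice. Suppose that $M\oplus P_1\cong P_2$ with $P_1,P_2$ permutation lattices. We obtain an exact sequence $0\to J\to P_0\oplus P_1\to P_2\to0$. Let $H$ be the kernel of the surjection from the absolute Galois group of $k(w)$ to $S_5$. It acts trivially on $J$, so $H^1(H,J)=0$. Taking $H$-invariants, we get an exact sequence of $S_5$-lattices
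\begin{equation}\label{e.perm}
0\to J\to P\to P'\to0
\end{equation}
with $P$ and $P'$ permutation lattices.

Let $C\subset S_5$ be cyclic of order $5$. Its normalizer is $C\rtimes Q$, where $Q\cong\bF_5^*$ acts faithfully on $C$. The Tate cohomology groups of $C$ with coefficients in $S_5$-lattices are representations of $Q$ over $\bF_5$. For a finite $S_5$-set $\Omega$ we have
$$H^1(C,\bZ[\Omega])=0,\qquad\widehat H^0(C,\bZ[\Omega])=\bF_5[\Omega^C].$$
Since $\bZ^5$ is free over $\bZ[C]$, we also have
$$\widehat H^0(C,J)=H^1(C,\bZ)=0,\qquad H^1(C,J)=H^2(C,\bZ)=\Hom(C,\bQ/\bZ).$$
The last group is a one-dimensional representation $\chi$ of $Q$, of order $4$. Thus \eqref{e.perm} gives an exact sequence of $\bF_5[Q]$-modules
$$0\to\widehat H^0(C,P)\to\widehat H^0(C,P')\to\chi\to0.$$
The algebra $\bF_5[Q]$ is semisimple. The first two terms are permutation representations, so they are self-dual, and each contains $\chi$ and $\chi^{-1}$ equally often. As $\chi\neq\chi^{-1}$, this contradicts exactness.
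\end{proof}

\subsection*{Conclusion}
Let $F_0,F_1\in k[x,y]$ be such that $\varphi=F_1/F_0$ is non-constant, and let $U$ be the hypersurface $N(\varphi;\xi)=1$ over the open set $\{F_0\neq0\}\subset\bA^2$. Its generic fiber over $\bA^2$ is the base change of $T$ along $\Qbar(w)\to k(x,y)$, $w\mapsto\varphi$. As for $W^\circ$, it follows that $U$ is irreducible.

\begin{lemma}\label{lem.retract}
The $k$-variety $U$ is retract rational.
\end{lemma}
\begin{proof}
By Fact~\ref{fact.retract} and base change, the identity of a dense open subset of $T_{k(x,y)}$ factors through an open subset of some $\bA^m_{k(x,y)}$. This factorization spreads out over a dense open subset of $\bA^2_k$. Hence the identity of a dense open subset of $U$ factors through an open subset of $\bA^{m+2}_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.concrete}]
Part (1) is Lemma~\ref{lem.retract}. For the other parts, choose an algebraically closed field $k'$ of transcendence degree greater than the cardinality of $k$, and let $K'$ be the field of Puiseux series over $k'$. Put $d=e-1\geq3$. Choose ternary forms $c,g_0,g_1,h_0,h_1$ over $k'$, of degrees $d,1,1,e,e$, all of whose coefficients are algebraically independent over $\bQ$. Then $A=\{c=0\}$ is smooth. Conditions (G1) and (G2) hold, because they are non-empty open conditions defined over $\Qbar$.

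The coefficients of the two forms $cg_i-th_i$ are algebraically independent over $\bQ$. By the choice of $k'$, there is an embedding $k\to K'$ over $\Qbar$ which sends the homogenization of $F_i$ to $cg_i-th_i$ for $i=0,1$. Equation \eqref{e.X} then reads $w_1F_0=w_0F_1$, and the variety it defines contains $U_{K'}$ as a non-empty open subset. So $X_{K'}$ is birational to the variety of Theorem~\ref{thm.main}, whose hypotheses hold by Lemma~\ref{lem.lattice}. If $X\times Y$ were stably rational, then so would be $X_{K'}\times Y_{K'}$. This proves Part (3).

By \eqref{e.monotone} and Theorem~\ref{thm.main}(1), we have $\ed(X)\geq\ed(A)+1$. Isomorphic smooth plane curves of degree $d\geq3$ are projectively equivalent, and their stabilizers in $\PGL_3$ are finite. So these curves fill out a subvariety of dimension $\binom{d+2}{2}-9$ of the moduli space of curves, and $A$ maps to its generic point over $\Qbar$. By Lemma~\ref{lem.albanese}(3), $A$ is defined over each of its stable fields of definition. Therefore
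$$\ed(A)\geq\binom{d+2}{2}-9=\binom{e+1}{2}-9,$$
which gives Part (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
Choose a smooth cubic $c$ and forms $g_0,g_1,h_0,h_1$ satisfying (G1) and (G2), all over $\Qbar$. Let $\lambda\in k$ be transcendental, and let $X$ be the $k$-scheme defined by \eqref{e.X} with $t=\lambda$. With $K'$ as in the previous proof, there is an embedding $k\to K'$ over $\Qbar$ which sends $\lambda$ to $t$. By Theorem~\ref{thm.main}, $X$ is a smooth projective sixfold and no product $X\times Y$ is stably rational. It contains the variety $U$ attached to $F_i=cg_i-\lambda h_i$ as an open subset. Here $F_1/F_0$ is non-constant, since its restriction to the plane at $t=0$ is $g_1/g_0$. So $X$ is retract rational by Lemma~\ref{lem.retract}. For $n>6$, take $X\times\bP^{n-6}$.
\end{proof}

We end by describing the example in terms of torsors, which is how it relates to \cite{Ofek}.

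\begin{remark}
The generic fiber of $X\to\bP^2$ is birational to the twist of a split torus by the $S_5$-torsor attached to $u^5-u=\varphi$. Writing $s=t/c$, we have
$$\varphi=\frac{g_1-sh_1}{g_0-sh_0}.$$
The parameters $c,s$ define a valuation of rank two on $k(t)(x,y)$ with residue field $k(A)$. The torsor is unramified at this valuation, and its residual part is the torsor attached to $u^5-u=\gamma$ over $k(A)$. This residual part gives the stratum $Z$. On the component $c=0$, whose function field is $k(A)(s)$, the function $\varphi$ can be used as a coordinate in place of $s$. There the torsor does not depend on the point of $A$, and we get the stratum $A\times W$. The positive genus of $A$ is what allows a stable birational map to see this difference. For $d\leq2$ the curve $A$ is rational, Lemma~\ref{lem.albanese} is not available, and our argument gives nothing.
\end{remark}

\end{document}
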